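\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\FF}{\mathsf F}

\title{Sums of exponentials, correlated design,\\
and oracle inequalities without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the estimation of a sum of $k$ complex exponentials from $n$
noisy values. This is a sparse regression problem in which compatibility
constants can be arbitrarily small. Known guarantees for computable
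estimators either require separated frequencies or lose logarithmic factors.
We show that the minimax rate $\sigma^2k\log(en/k)$ is attained in polynomial
time, with no condition on frequencies, damping or amplitudes. The proof
combines an entropy bound, used in place of the dual norm bound, with a
constant-factor approximation algorithm for least squares fitting by
exponentials. The estimator also works with only $O(k\log^5 n)$ of the $n$
values, whereas earlier sample sizes without separation were at least
quadratic in $k$.
\end{abstract}

\section{Introduction}\label{intro}

We construct a polynomial-time minimax estimator for sums of exponentials.
The model is
$$Y_t=f^0_t+\epsilon_t,\qquad f_t^0=\sum_{j=1}^k a_j\zeta_j^{\,t},
\qquad t=0,\dots,n-1,$$
with unknown complex numbers $a_j,\zeta_j$ and noise of level $\sigma$.
The case $|\zeta_j|=1$ is known as line spectral estimation. If the $\zeta_j$
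are $n$-th roots of unity, the design is orthogonal, and the minimax squared
Euclidean error has order $\sigma^2k\log(en/k)$. In general, the $\zeta_j$
may cluster and the amplitudes may be huge and cancel. Least squares is then
a non-convex problem, and the compatibility constants needed for its Lasso
relaxation tend to zero. For arbitrary designs, there is evidence that
efficient algorithms cannot avoid such constants \cite{ZWJ}.

The Lasso over all frequencies obeys a bound that grows with $\sum|a_j|$
\cite{BTR}. It has error $O(\sigma^2k\log n)$ if the frequencies are a
sufficiently large multiple of $1/n$ apart \cite{TBR}. The adaptive filters
of \cite{JN,HJNO} need no separation, but lose powers of $k$. The strongest
result we know is that of Ostrovskii \cite{Ost}, whose convex estimator has,
with probability $1-e^{-s}$, squared error of order
\begin{equation}\label{ostrovskii}
\sigma^2\bigl(k\log(en)+s\bigr)\,\log^2(ek)\,\log(en/k).
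\end{equation}
This leaves open whether correlation has any price at all, statistical or
computational. We prove that it has none: the rate
$$\sigma^2\bigl(k\log(en/k)+s\bigr)$$
is attainable in polynomial time.

The gap is wider when only some of the $Y_t$ are observed. For frequencies on
the grid, a sample size nearly linear in $k$ suffices \cite{RV,BIK}. Off the
grid, this is known under separation or incoherence conditions
\cite{TBSR,CC}. The problem without such conditions was taken up, in
continuous time, in \cite{CKPS}. The sample sizes we know of are at least
quadratic in $k$, even with exhaustive search \cite{CP,ELMM}, and the
efficient algorithm of \cite{SSWZ} uses about $k^4$ values. We show that
$O(k\log^5n)$ values are enough.

Our noise bound is related to an idea of van de Geer and Lederer \cite{vdGL}. For
correlated design, they use entropy to replace the dual norm bound by an
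inequality of the type
\begin{equation}\label{vdgl}
|\langle\epsilon,f_\beta\rangle|\le
\lambda_0\|f_\beta\|^{1-\alpha}\|\beta\|_1^{\alpha},
\end{equation}
where $f_\beta$ is the linear combination with coefficients $\beta$. This
gives ``slow rates'', which are free of compatibility constants but grow with
the size of the target. We establish the extreme case $\alpha=0$ of
(\ref{vdgl}) on a cone which contains all short exponential sums and on which
one can project efficiently. The resulting slow rate grows only like the
square root of the size of the target. Applied to the \emph{residual} of a
current estimate, it is therefore a contraction.

To repeat the contraction, the updated estimate must be turned back into a
short exponential sum. For this we give an algorithm that solves the
non-convex least squares problem up to constant factors in the error and in
the number of terms. This problem is also known as Hankel structured low-rank
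approximation \cite{Mar}. We are not aware of an earlier polynomial-time
guarantee of this kind.

\section{Organization of the paper}

Section \ref{notation} introduces the signal class, the cone and the two
observation schemes. The estimator and its oracle inequalities are given in
Section \ref{main}, on an event where the noise is suitably bounded.
Section \ref{dual} shows that this event has large probability.
Section \ref{geometry} relates exponential sums to rational functions,
describes the least squares algorithm, and bounds the relevant entropy.
We summarize in Section \ref{conclusion}. All proofs are collected in
Section \ref{proofs}.

\section{Notation and definitions}\label{notation}

Let $n\ge2$ and $1\le k\le n$, and put
$$D_k:=k\log(en/k).$$
Vectors in $\C^n$ are indexed by $0,\dots,n-1$. We use the real inner product
$\langle u,v\rangle:={\rm Re}\sum_t u_t\bar v_t$ and the unnormalized
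Euclidean norm $\|\cdot\|$. The letter $C$ denotes universal constants, whose
value may change from line to line.

\subsection{Signals of order $d$}

{\bf Definition} {\it A vector $f\in\C^n$ has {\rm order at most $d$} if, for
some non-zero $(q_0,\dots,q_d)\in\C^{d+1}$,
\begin{equation}\label{recurrence}
\sum_{j=0}^d q_jf_{t-j}=0,\qquad d\le t\le n-1 .
\end{equation}
The set of these vectors is denoted by $\cS_d$.}

The sets $\cS_d$ are closed and increasing, with $\cS_d=\C^n$ for $d\ge n$.
The set $\cS_k$ contains all sums of $k$ exponentials and all their limits,
for instance the polynomials of degree less than $k$. From now on, $f^0$ is an
arbitrary vector, and ${\rm f}_k$ is a point of $\cS_k$ nearest to it.

\subsection{Piecewise monotone spectra}

Let $z_l:=e^{2\pi il/n}$. The \emph{spectrum} of $f$ is its unitary Fourier
transform
$$(\FF f)_l:=n^{-1/2}\sum_t f_tz_l^t,\qquad l=0,\dots,n-1 .$$

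{\bf Definition} {\it The cone $\cM_k$ consists of those $u\in\C^n$ for which
each of the sequences ${\rm Re}\,\FF u$ and ${\rm Im}\,\FF u$ can be cut into
at most $41k$ consecutive monotone pieces. We write
$$\|v\|_{(k)}:=\max\{\langle v,u\rangle:\ u\in\cM_k,\ \|u\|\le1\}.$$}

The cone is closed and symmetric, though in general not convex. We have
$\|v\|_{(k)}\le\|v\|$, with equality on $\cM_k$. Let $H(v)$ be a point of
$\cM_k$ nearest to $v$. It can be found in $O(n^3)$ operations. For the real
and the imaginary part of $\FF v$ separately, one computes the best increasing
and decreasing fit on every interval, and selects the partition by dynamic
programming.

\subsection{Observation schemes}

A random vector $\epsilon$ is called \emph{$\sigma$-sub-Gaussian} if
$\EE\exp\langle\epsilon,u\rangle\le\exp(\sigma^2\|u\|^2/2)$ for all $u$.
We assume this of the errors, and write the data as
$$b=Af^0+\xi$$
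with a known matrix $A$. For \emph{complete data}, $A=I$, $b=Y$ and
$\xi=\epsilon$.

For \emph{subsampled data}, we draw times $t_1,\dots,t_M$, independently of
each other and of $\epsilon\in\C^M$, from the distribution
$$\pi(t):=\frac1{2n}+\frac{\kappa(t)}{2\sum_{t'}\kappa(t')},\qquad
\kappa(t):=\frac1{\min\{t+1,n-t\}} .$$
We observe $f^0_{t_j}+\epsilon_j$ and set
$$(Af)_j:=\frac{f_{t_j}}{\sqrt{M\pi(t_j)}},\qquad
\xi_j:=\frac{\epsilon_j}{\sqrt{M\pi(t_j)}} .$$
Then $\EE\|Af\|^2=\|f\|^2$, and given the times, $\xi$ is
$\sigma\sqrt{2n/M}$-sub-Gaussian. Similar densities appear in \cite{KW,CP}.
Uniform sampling would fail, because $(1,0,\dots,0)\in\cS_1$.

\section{Main result}\label{main}

We work on the event
$$\cT:=\bigl\{\|A^*\xi\|_{(k)}\le\lambda_0\bigr\}.$$
For complete data, it says that (\ref{vdgl}) holds on $\cM_k$ with $\alpha=0$.
We also require
\begin{equation}\label{isometry}
\|(A^*A-I)h\|_{(k)}\le\|h\|/448\qquad\text{for all }h\in\cM_k ,
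\end{equation}
which is trivially true when $A=I$. Both conditions are verified in
Section \ref{dual}.

The next lemma is our counterpart of the slow rates in \cite{vdGL}.

\begin{lemma}\label{slow}
For all $h\in\cM_k$ and $v\in\C^n$,
$$\|H(h+v)-h\|\le2\|v\|_{(k)}+2\sqrt{\|v\|_{(k)}\|h\|}
\le\frac{\|h\|}{14}+16\|v\|_{(k)} .$$
\end{lemma}

We will take for $h$ the error of the current estimate. It lies in $\cM_k$
as long as that estimate has small order. The order is kept small by the
following approximate least squares map, which is constructed in
Section \ref{lp}.

\begin{theorem}\label{fit}
Let $\tau>0$. For every $g\in\C^n$, one can compute $\Pi(g)\in\cS_{4k+1}$ with
$$\|g-\Pi(g)\|\le6\min_{f\in\cS_k}\|g-f\|+\tau$$
by solving $O(n\log(2+\|g\|/\tau))$ linear programs, each with $O(n)$
variables and constraints.
\end{theorem}

Fix a numerical tolerance $\tau>0$. Starting from $f^{(0)}:=0$, define
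\begin{equation}\label{iteration}
f^{(j+1)}:=\Pi\Bigl(f^{(j)}+H\bigl(A^*(b-Af^{(j)})\bigr)\Bigr).
\end{equation}
The estimator is $\hat f=\hat f_k:=f^{(J)}$, where $J\ge0$ is the first
integer with $(3/4)^J\|A^*b\|\le\tau$.

\begin{theorem}\label{oracle}
Assume (\ref{isometry}). Then $\hat f\in\cS_{4k+1}$, and on $\cT$, for all
$f\in\cS_k$,
\begin{equation}\label{mainbound}
\|\hat f-f\|\le450\lambda_0+900\|A(f-f^0)\|+6\tau .
\end{equation}
For complete data, $\tilde f:=\hat f+H(Y-\hat f)$ moreover satisfies on $\cT$
\begin{equation}\label{sharp}
\|\tilde f-f^0\|\le\|{\rm f}_k-f^0\|+1802\lambda_0+\tau .
\end{equation}
With $L:=\log(2+\|A^*b\|/\tau)$, the computation takes $O(nL^2)$ linear
programs as in Theorem \ref{fit}, and a number of further operations
polynomial in $L$ and the dimensions of $A$.
\end{theorem}

\begin{remark}
The constants were chosen to keep the proofs short. The size of the signal
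affects only the running time, and only through its logarithm.
\end{remark}

\begin{remark}
Polynomial time is meant in the sense of Theorem \ref{oracle}. The linear
programs do not hide a need for exponential precision. Rounding their input
$\FF g$ to accuracy $\tau$, and rounding the bounds $w_l$ in (\ref{program})
up to powers of two, changes only the constants. All coefficients then lie in
a number field of degree $O(n)$, where linear programs can be solved in
polynomial time \cite{Beling}.
\end{remark}

\begin{remark}
Alternating between two approximate projections, as in (\ref{iteration}),
follows the scheme of Hegde, Indyk and Schmidt \cite{HIS} for model-based
compressed sensing. Our contribution is to provide such projections for
$\cS_k$, together with a noise bound of the exact order.
\end{remark}

\begin{corollary}\label{complete}
Consider complete data, and let $\tau\le\sigma$ and $s>0$.\\
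a) With probability at least $1-e^{-s}$,
$$\|\tilde f-f^0\|\le\|{\rm f}_k-f^0\|+C\sigma\sqrt{k\log(en/k)+s}.$$
The same holds for $\hat f$, with a factor $C$ in front of the first term.
If the real and imaginary parts of the errors are independent
${\cal N}(0,\sigma^2)$, then both estimators attain the minimax rate
$$\inf_{\check f}\sup_{f^0\in\cS_k}\EE\|\check f-f^0\|^2
\asymp\sigma^2k\log(en/k),$$
uniformly in $1\le k\le n$.\\
b) Let $\hat k$ minimize $\|Y-\hat f_k\|^2+C_1\sigma^2D_k$ over
$1\le k\le n$, for a suitable universal constant $C_1$. With probability at
least $1-e^{-s}$,
$$\|\hat f_{\hat k}-f^0\|^2\le
C\min_{k}\Bigl\{\|{\rm f}_k-f^0\|^2+\sigma^2(D_k+s)\Bigr\}.$$
\end{corollary}

\begin{corollary}\label{subsampled}
Consider subsampled data with $M\ge Ck\log^5(en)$.\\
a) With probability at least $1-n^{-2}$, the sampled times have the following
property: for every $f^0\in\cS_k$, noiseless data give
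$\|\hat f-f^0\|\le6\tau$.\\
b) For every $f^0\in\C^n$, $s>0$ and $0<\gamma<1$, with probability at least
$1-n^{-2}-e^{-s}-\gamma$,
$$\frac{\|\hat f-f^0\|^2}{n}\le C\left(\frac{\|{\rm f}_k-f^0\|^2}{\gamma n}
+\sigma^2\,\frac{k\log(en/k)+s}{M}+\frac{\tau^2}{n}\right).$$
\end{corollary}

The sample size does not depend on $\tau$, so part a) is a statement of exact
recovery. We also obtain the sample complexity of the continuous-time problem
of \cite{CKPS} up to logarithmic factors, since at least $k$ values are
needed there.

\begin{corollary}\label{continuous}
Let $y=x+g$ on $[0,1]$, where $g\in L_2$ is arbitrary and
$x(t)=\sum_{j\le k}a_je^{i\omega_jt}$ with $\omega_j\in[-F,F]$, $F\ge2$.
Let $0<\delta\le1/2$. From the values of $y$ at $O(k\log^5(kF/\delta))$ random
points, one can compute, in time polynomial in $kF/\delta$, a step function
$\hat x$ such that with probability at least $0.9$
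$$\|\hat x-x\|_{L_2}\le C\|g\|_{L_2}+\delta\|x\|_{L_2}.$$
\end{corollary}

\section{Replacing the dual norm bound}\label{dual}

We describe $\cM_k$ by means of an auxiliary design. For each non-empty
interval $I\subset\{0,\dots,n-1\}$, let
$$\psi_I:=\FF^{-1}{\bf 1}_I/\sqrt{|I|},$$
and write $f_\beta:=\sum_I\beta_I\psi_I$ for complex coefficients $\beta_I$.
The localized $\ell_1$-ball
$$\cF:=\bigl\{f_\beta:\ \|\beta\|_1\le C_0\sqrt{D_k},\ \|f_\beta\|\le1\bigr\}$$
contains all $u\in\cM_k$ with $\|u\|\le1$. This follows from
Lemma \ref{entropy}, which also fixes the universal constant $C_0\ge1$.

For complete data, the dual norm bound would now give $\lambda_0$ of order
$\sigma\sqrt{D_k\log n}$. But overlapping intervals are highly correlated.
As in \cite{vdGL}, working with covering numbers of the design instead of its
cardinality removes the extra logarithm. For Gaussian noise, related bounds on
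cones of monotone sequences are known in shape-restricted regression, see for
example \cite{Bellec}.

{\bf Definition} {\it The matrix $A$ is {\rm regular} if
$\bigl|\|Af\|^2-\|f\|^2\bigr|\le1/896$ for all $f\in\cF$.}

\begin{theorem}\label{noise}
Let $A$ be a fixed regular matrix. Then (\ref{isometry}) holds. If $\xi$ is
$\sigma_0$-sub-Gaussian and $\lambda_0=C\sigma_0\sqrt{D_k+s}$, then $\cT$ has
probability at least $1-e^{-s}$.
\end{theorem}

To check regularity, we quote Theorem 1.1 of \cite{BDJR}, in the case of fixed
accuracy. It refines an entropy argument of \cite{RV}, and does not require
orthogonality.

\begin{theorem}\label{quoted}
For each $0<\delta<1$ there is a constant $C_\delta$ with the following
property. Let $X_1,\dots,X_M\in\C^p$ be i.i.d.\ with $\|X_1\|_\infty\le K$.
Let $T\subset\{\beta:\|\beta\|_1\le R\}$, where $KR\ge2$, and suppose that
$\EE|X_1^T\beta|^2\le1$ on $T$. If $M\ge C_\delta K^2R^2\log(ep)\log^2(KR)$,
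then
$$\sup_{\beta\in T}\Bigl|\frac1M\sum_{j=1}^M|X_j^T\beta|^2
-\EE|X_1^T\beta|^2\Bigr|\le\delta$$
with probability at least $1-2\exp[-M/(C_\delta K^2R^2)]$.
\end{theorem}

\begin{corollary}\label{regular}
For subsampled data with $M\ge Ck\log^5(en)$, the matrix $A$ is regular with
probability at least $1-n^{-2}$.
\end{corollary}

\section{Recurrences, linear programs and entropy}\label{geometry}

\subsection{Recurrences and rational functions}

The spectrum of an exponential sum is rational. This fact is classical, and
is the basis of numerical methods such as \cite{DPP}. We need it in the
following form.

\begin{lemma}\label{rational}
Let $d,d'\ge1$.\\
a) We have $f\in\cS_d$ if and only if there are polynomials $q\ne0$ and $p$,
with $\deg q\le d$ and $\deg p<d$, such that $q(z_l)(\FF f)_l=p(z_l)$ for all
$l$.\\
b) We have $\cS_d+\cS_{d'}\subset\cS_{d+d'}$. Changing $j$ entries of the
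spectrum raises the order by at most $j$.\\
c) The vectors for which $q$ in a) can be chosen without zeros on the unit
circle are dense in $\cS_d$.\\
d) We have $\cS_{10k}\subset\cM_k$.
\end{lemma}

\subsection{Least squares by linear programming}\label{lp}

Let $g\in\C^n$, and let $w_0,\dots,w_{n-1}>0$ be error bounds, one for each
frequency. We look for Laurent polynomials $P$ and $Q$, with powers between
$-2k$ and $2k$ and with $Q$ real on the unit circle, such that for all $l$
\begin{equation}\label{program}
Q(z_l)\ge1,\qquad \bigl|Q(z_l)(\FF g)_l-P(z_l)\bigr|_\infty\le w_lQ(z_l).
\end{equation}
Here $|z|_\infty:=\max\{|{\rm Re}\,z|,|{\rm Im}\,z|\}$. These are linear
inequalities in $12k+3$ real unknowns. If they are infeasible, then a basic
solution of the alternative system in Farkas' lemma provides a set $B$ of at
most $12k+4$ indices whose inequalities are already infeasible. We call $B$ an
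\emph{obstruction}.

The linearization (\ref{program}) is standard in uniform rational
approximation \cite{Cheney,SMD}, where $w$ is given. For least squares, the
difficulty is that the right $w$ is unknown. The next lemma shows that a
constant fraction of the bounds in any obstruction are really too small.

\begin{lemma}\label{obstruction}
Let $B$ be an obstruction and $f\in\cS_k$. Then at least $k+1$ indices
$l\in B$ satisfy $w_l\le|(\FF(g-f))_l|$.
\end{lemma}

{\bf Definition} {\it A {\rm trial with step $\eta$} starts with $w_l^2=\eta$
for all $l$. As long as (\ref{program}) is infeasible, it finds an obstruction
$B$ and adds $\eta$ to $w_l^2$ for each $l\in B$. It is abandoned once $n$
obstructions have been found. Run trials with steps $\eta=2^j\tau^2/(2n)$,
$j=0,1,\dots$, until one of them reaches a solution $(P,Q)$. Then $\Pi(g)$ is
the vector with spectrum $(P(z_l)/Q(z_l))_l$.}

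Two familiar devices meet here. Spare degrees absorb outliers, as in the
Welch--Berlekamp decoder \cite{WB}. Raising all weights on a small violated
set is used in \cite{BYE,Clarkson}.

\subsection{Entropy of piecewise monotone spectra}

Let $N(\delta,\cG)$ be the smallest number of Euclidean balls of radius
$\delta$ that cover a set $\cG$.

\begin{lemma}\label{entropy}
There are a universal constant $C_0\ge1$ and a compact set $\cG\ni0$ of
vectors of norm at most $2$ with the following properties.\\
a) Every $u\in\cM_k$ with $\|u\|\le1$ lies in
${\rm conv}(\cG)+i\,{\rm conv}(\cG)$.\\
b) For $0<\delta\le4$, we have $\log N(\delta,\cG)\le CD_k\log(8/\delta)$.\\
c) For $g,g'\in\cG$, we can write $g-g'=f_\beta$ with
$\|\beta\|_1\le\frac14C_0\sqrt{D_k}\,\|g-g'\|$.
\end{lemma}

\section{Conclusion}\label{conclusion}

In terms of prediction error, sums of $k$ arbitrary exponentials are as easy
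to estimate as $k$-sparse vectors under orthogonal design, and polynomial time
suffices. An entropy bound gives a slow rate without compatibility constants,
and approximate least squares allows one to iterate it down to the minimax
rate.

Some finer questions are not settled here. The fitted signal has order up to
$4k+1$ rather than $k$, and may be damped even when the truth is not. We do
not claim that the power of the logarithm in the sample size is optimal.
Finally, the running time in Corollary \ref{continuous} is polynomial in $F$,
whereas the algorithms of \cite{CKPS,SSWZ}, which use more samples, run in
time polynomial in $k$ and $\log F$ for fixed $\delta$.

\section{Proofs}\label{proofs}

{\bf Proof of Lemma \ref{slow}.}
Let $\tilde h:=H(h+v)$, $x:=\|\tilde h-h\|$ and $\lambda:=\|v\|_{(k)}$.
Since $h\in\cM_k$, we have $\|h+v-\tilde h\|^2\le\|v\|^2$. Expanding the
square gives
$$x^2\le2\langle v,\tilde h-h\rangle\le2\lambda(\|\tilde h\|+\|h\|)
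\le2\lambda x+4\lambda\|h\| .$$
Hence $x\le2\lambda+2\sqrt{\lambda\|h\|}$. For the second inequality, use
$2\sqrt{\lambda\|h\|}\le\|h\|/14+14\lambda$.
\hfill$\square$

{\bf Proof of Theorem \ref{fit}.}
Let $f\in\cS_k$ and $r:=\FF(g-f)$. Consider a trial with step $\eta$, in which
$N$ obstructions are found. When the index $l$ occurs in an obstruction for
the $j$-th time, we have $w_l^2=j\eta$. It therefore occurs at most
$|r_l|^2/\eta$ times with $w_l\le|r_l|$. By Lemma \ref{obstruction}, every
obstruction accounts for at least $k+1$ such occurrences. Thus
\begin{equation}\label{count}
(k+1)N\eta\le\|r\|^2 .
\end{equation}
In particular, a trial can be abandoned only if $2n\eta\le\|r\|^2$. Taking
$f=0$, we see that there are $O(\log(2+\|g\|/\tau))$ trials. Each of them
solves $O(n)$ linear programs.

Now let $f$ be nearest to $g$ in $\cS_k$, and consider the last trial. If it
is also the first, then $2n\eta=\tau^2$. Otherwise the trial with step
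$\eta/2$ was abandoned, so that $n\eta\le\|r\|^2$. In both cases,
(\ref{program}) and (\ref{count}) give
$$\|g-\Pi(g)\|^2\le2\sum_lw_l^2\le2n\eta+2(12k+4)N\eta
\le\tau^2+26\|r\|^2 .$$
Finally, $z^{2k}Q\ne0$ and $z^{2k}P$ are polynomials of degree at most $4k$.
By Lemma \ref{rational} a), $\Pi(g)\in\cS_{4k+1}$.
\hfill$\square$

{\bf Proof of Theorem \ref{oracle}.}
Fix $f\in\cS_k$, and put $\lambda:=\|A^*(b-Af)\|_{(k)}$ and $h_j:=f-f^{(j)}$.
All iterates lie in $\cS_{4k+1}$, so $h_j\in\cS_{5k+1}\subset\cM_k$ by
Lemma \ref{rational}. We have $A^*(b-Af^{(j)})=h_j+v_j$, where
$$v_j:=(A^*A-I)h_j+A^*(b-Af),\qquad
\|v_j\|_{(k)}\le\|h_j\|/448+\lambda .$$
The argument of $\Pi$ in (\ref{iteration}) is $g_j:=f^{(j)}+H(h_j+v_j)$.
By Lemma \ref{slow},
$$\|g_j-f\|=\|H(h_j+v_j)-h_j\|\le\tfrac3{28}\|h_j\|+16\lambda .$$
Theorem \ref{fit} and the triangle inequality yield
$$\|h_{j+1}\|\le7\|g_j-f\|+\tau\le\tfrac34\|h_j\|+112\lambda+\tau ,$$
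and so $\|h_j\|\le(3/4)^j\|f\|+448\lambda+4\tau$ for all $j$.
Because $f\in\cM_k$,
$$\|f\|=\|f\|_{(k)}\le\|A^*b\|+\lambda+\|f\|/448 ,$$
whence $\|f\|\le2\|A^*b\|+2\lambda$. By the choice of $J$, we arrive at
$$\|\hat f-f\|\le450\lambda+6\tau .$$
Condition (\ref{isometry}) implies $\|Au\|\le2\|u\|$ on $\cM_k$. On $\cT$ we
therefore have $\lambda\le\lambda_0+2\|A(f-f^0)\|$, and (\ref{mainbound})
follows.

For $f=0$, the same estimates show that $\|g_j\|\le C(\|A^*b\|+\tau)$. As
$J=O(L)$, this proves the statement on the running time.

For (\ref{sharp}), take $f={\rm f}_k$ and write
$$a:=\|f-f^0\|,\quad x:=\|\tilde f-f^0\|,\quad h:=f-\hat f,\quad
\tilde h:=\tilde f-\hat f .$$
Both $h$ and $\tilde h$ lie in $\cM_k$, and $\|Y-\tilde f\|\le\|Y-f\|$ by the
definition of $H$. Also, $\|\tilde h\|\le x+a+\|h\|$. Hence, on $\cT$,
$$x^2\le a^2+2\langle\epsilon,\tilde h-h\rangle
\le a^2+2\lambda_0(x+a+2\|h\|).$$
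By (\ref{mainbound}), $\|h\|\le900(a+\lambda_0+\tau)$. Consequently,
$$(x-\lambda_0)^2\le(a+\lambda_0)^2+3600\lambda_0(a+\lambda_0+\tau)
\le(a+\tau+1801\lambda_0)^2 ,$$
which gives (\ref{sharp}).
\hfill$\square$

{\bf Proof of Corollary \ref{complete}.}
a) The identity matrix is regular, so the probability bounds follow from
Theorems \ref{oracle} and \ref{noise}. Integration over $s$ bounds the risk.
For the lower bound, note that $\cS_k$ contains every vector with $k$-sparse
spectrum, and that $\FF$ preserves the law of the Gaussian noise. The minimax
risk for $k$-sparse Gaussian means in dimension $n$ is at least a universal
multiple of $\sigma^2k\log(en/k)$, see \cite{BM}.

b) Apply Theorem \ref{noise} for each $k$, with $s+k$ in place of $s$. Since
$D_k\ge k$, there is a universal $C_2$ such that, with probability at least
$1-e^{-s}$,
$$\|\epsilon\|_{(k)}^2\le\lambda_k^2:=C_2\sigma^2(D_k+s)
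\qquad\text{for all }k .$$
Take $C_1:=4C_2$. Fix $k$, and let $m:=\max\{k,\hat k\}$,
$x:=\|\hat f_{\hat k}-f^0\|$ and $x':=\|\hat f_k-f^0\|$. Then
$\hat f_{\hat k}-\hat f_k\in\cS_{8m+2}\subset\cM_m$. The definition of
$\hat k$ gives
$$x^2+4\lambda_{\hat k}^2\le x'^2+4\lambda_k^2+2\lambda_m(x+x').$$
The last term is at most $(x^2+x'^2)/2+4\lambda_k^2+4\lambda_{\hat k}^2$.
Thus $x^2\le3x'^2+16\lambda_k^2$. It remains to bound $x'$ by
(\ref{mainbound}) with $\lambda_0=\lambda_k$.
\hfill$\square$

{\bf Proof of Corollary \ref{subsampled}.}
By Corollary \ref{regular} and Theorem \ref{noise}, condition
(\ref{isometry}) holds with probability at least $1-n^{-2}$. Part a) is
(\ref{mainbound}) with $f=f^0$ and $\lambda_0=0$. For b), condition on the
times and use Theorem \ref{noise} with $\sigma_0=\sigma\sqrt{2n/M}$. By
Markov's inequality, $\|A({\rm f}_k-f^0)\|^2\le\|{\rm f}_k-f^0\|^2/\gamma$
with probability at least $1-\gamma$. Now apply (\ref{mainbound}) with
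$f={\rm f}_k$.
\hfill$\square$

{\bf Proof of Corollary \ref{continuous}.}
Let $V\subset L_2[0,1]$ be the span of the functions $e^{i\omega_jt}$. It is
shown in \cite{CKPS} that $\sup_{[0,1]}|v|^2\le\Lambda\|v\|_{L_2}^2$ on $V$,
with $\Lambda=Ck^4\log^3(2k)\le Ck^5$. Let $\partial$ denote differentiation
on $V$. The operator $\partial+\partial^*$ has quadratic form
$|v(1)|^2-|v(0)|^2$, so its Frobenius norm is at most $2\Lambda$. Choose an
orthonormal basis in which $\partial$ is upper triangular. Its diagonal entries
are then among the $i\omega_j$, and its entries above the diagonal agree with
those of $\partial+\partial^*$. Therefore
$$\|x'\|_{L_2}\le(F+2\Lambda)\|x\|_{L_2}.$$

Take $n:=\lceil C(F+k^5)/\delta\rceil$, and let $U$ be uniform on $[0,1)$.
Put $f^0_t:=y((t+U)/n)$ and $f_t:=x((t+U)/n)$, so that $f\in\cS_k$. Subsample
$f^0$, without further noise, and use $\tau:=\|b\|/n$. (If $b=0$, then
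$\hat f=0$ and (\ref{mainbound}) holds for every $\tau>0$.) We have
$$\EE\|A(f-f^0)\|^2=n\|g\|_{L_2}^2,\qquad\EE\|b\|^2=n\|y\|_{L_2}^2 .$$
By Markov's inequality, Corollary \ref{regular} and (\ref{mainbound}), with
probability at least $0.9$,
$$\|\hat f-f\|/\sqrt n\le C\|g\|_{L_2}+C\|y\|_{L_2}/n .$$
Let $\hat x$ equal $\hat f_t$ on $[t/n,(t+1)/n)$. The left side above is the
$L_2$-distance from $\hat x$ to the step function built in the same way from
$f$. By the Cauchy--Schwarz inequality on each cell, that step function is
within $\|x'\|_{L_2}/n$ of $x$. The claim follows from the choice of $n$.
\hfill$\square$

{\bf Proof of Theorem \ref{noise}.}
Let $h,u\in\cM_k$ have norm at most $1$. By Lemma \ref{entropy} a) and c),
they belong to the convex symmetric set $\cF$, and so do $v_\pm:=(h\pm u)/2$.
With $E:=A^*A-I$, we obtain
$$\langle Eh,u\rangle=\langle Ev_+,v_+\rangle-\langle Ev_-,v_-\rangle
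\le1/448 .$$
This is (\ref{isometry}).

By Lemma \ref{entropy} c), normalized differences of elements of $\cG$ also lie
in $\cF$. Thus $\|A(g-g')\|\le2\|g-g'\|$ on $\cG$, and the process
$\langle\xi,Ag\rangle$ has sub-Gaussian increments with parameter
$2\sigma_0\|g-g'\|$. Dudley's inequality \cite[Theorem 8.1.6]{Ver} and
Lemma \ref{entropy} b) show that, with probability at least $1-e^{-s}/2$,
$$\sup_{g\in\cG}\langle\xi,Ag\rangle\le
C\sigma_0\Bigl(\int_0^4\sqrt{\log N(\delta,\cG)}\,d\delta+\sqrt{s+2}\Bigr)
\le C\sigma_0\sqrt{D_k+s}.$$
The same holds for $i\cG$. By Lemma \ref{entropy} a), the sum of the two
suprema bounds $\|A^*\xi\|_{(k)}$.
\hfill$\square$

{\bf Proof of Corollary \ref{regular}.}
For $1\le t\le n-1$, the geometric sum $\sum_{l\in I}z_l^{-t}$ is bounded in
modulus both by $|I|$ and by $n/(2\min\{t,n-t\})$. Multiplying the two bounds,
we find
$$|(\psi_I)_t|^2\le\frac1{2\min\{t,n-t\}}\le\kappa(t).$$
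Also, $|(\psi_I)_0|^2\le1=\kappa(0)$, and $\sum_t\kappa(t)\le2\log(en)$. Hence
the vectors
$$X_j:=\bigl((\psi_I)_{t_j}/\sqrt{\pi(t_j)}\bigr)_I$$
have $p\le n^2$ entries, all bounded by $K:=2\sqrt{\log(en)}$. They satisfy
$\EE|X_j^T\beta|^2=\|f_\beta\|^2$ and
$M^{-1}\sum_j|X_j^T\beta|^2=\|Af_\beta\|^2$. Apply Theorem \ref{quoted} with
$R=C_0\sqrt{D_k}$, $T=\{\beta:\|\beta\|_1\le R,\ \|f_\beta\|\le1\}$ and
$\delta=1/896$. The claim follows because $K^2R^2\le Ck\log^2(en)$ and
$\log(KR)\le C\log(en)$.
\hfill$\square$

{\bf Proof of Lemma \ref{rational}.}
For $d\ge n$, parts a) and c) follow by interpolation with $q=1$. In these two
parts we therefore assume $d<n$.

a) Let $q(z)=\sum_{j\le d}q_jz^j$, and let $p$ be the remainder of
$n^{-1/2}q(z)\sum_tf_tz^t$ modulo $z^n-1$. This is the unique polynomial of
degree less than $n$ with $p(z_l)=q(z_l)(\FF f)_l$ for all $l$. For
$d\le t\le n-1$, its coefficient of $z^t$ is $n^{-1/2}\sum_jq_jf_{t-j}$.
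So $\deg p<d$ is equivalent to (\ref{recurrence}).

b) If $(p,q)$ and $(\tilde p,\tilde q)$ represent two vectors as in a), then
$(p\tilde q+\tilde pq,\,q\tilde q)$ represents their sum. Changing one entry
of the spectrum adds a single exponential, which lies in $\cS_1$.

c) Write (\ref{recurrence}) as $T_qf=0$. The rows of $T_q$ are distinct shifts
of one non-zero vector, so they are linearly independent. The orthogonal
projection $I-T_q^*(T_qT_q^*)^{-1}T_q$ on the kernel is thus continuous in
$q\ne0$. For $\rho<1$ close to $1$, the polynomial $q(\rho z)$ has no zeros on
the unit circle. The projections of $f$ on the corresponding kernels converge
to $f$ as $\rho\to1$.

d) Let $d=10k$. Since $\cM_k$ is closed, by c) we may suppose that $q$ has no
zeros on the unit circle. As a function of $\theta$, the real part of
$(p/q)(e^{i\theta})$ is then $P/Q$, where $P={\rm Re}(p\bar q)$ and
$Q=|q|^2>0$ are real trigonometric polynomials of degree at most $d$. The
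numerator $P'Q-PQ'$ of its derivative has degree at most $2d$. It either
vanishes identically or has at most $4d$ zeros in $[0,2\pi)$. This gives at
most $4d+1\le41k$ monotone pieces. The imaginary part is treated in the same
way.
\hfill$\square$

{\bf Proof of Lemma \ref{obstruction}.}
Suppose there are at most $k$ such indices. At each of them, replace
$(\FF f)_l$ by $(\FF g)_l$. By Lemma \ref{rational} b), the resulting vector
$f'$ lies in $\cS_{2k}$. It satisfies
$$|(\FF g)_l-(\FF f')_l|<w_l\qquad\text{for all }l\in B .$$
These inequalities are strict. By Lemma \ref{rational} c), they remain true
with $p(z_l)/q(z_l)$ in place of $(\FF f')_l$, for some polynomials $p,q$ of
degree at most $2k$ such that $q$ has no zeros on the unit circle. Rescale $p$
and $q$ so that $|q|\ge1$ there. On the circle, $P:=p\bar q$ and $Q:=|q|^2$
are Laurent polynomials with powers between $-2k$ and $2k$. They satisfy
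(\ref{program}) for all $l\in B$, so $B$ is not an obstruction.
\hfill$\square$

{\bf Proof of Lemma \ref{entropy}.}
We work with spectra, and apply $\FF^{-1}$ at the end. Let
$m:=\min\{82k,n\}$. Cut $\{0,\dots,n-1\}$ into at most $m$ intervals. Starting
from one of its two ends, cut each interval into blocks of lengths
$1,2,4,\dots$, the last of which may be shorter. Call the resulting partitions
\emph{admissible}. There are at most $2^m(en/m)^m\le e^{CD_k}$ of them. An
interval of length $\ell$ yields at most $1+\log_2\ell$ blocks. By concavity,
an admissible partition therefore has at most $2m\log(en/m)\le CD_k$ blocks.

Let $\cG$ consist of all vectors
$$\sum_Bc_B\frac{{\bf 1}_{I_B}}{\sqrt{|B|}},\qquad
c_B\in\mathbb R,\quad\sum_Bc_B^2\le3,$$
where $B$ runs through the blocks of an admissible partition and
$I_B\subset B$ is an interval, possibly empty. This set is compact, contains
$0$, and lies in the ball of radius $2$.

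a) Let $r$ be a real vector with $\|r\|\le1$ and at most $41k$ monotone
pieces. Split each piece where the sign changes. This gives at most $m$
intervals, on each of which $r$ has one sign and $|r|$ is monotone. Form the
blocks starting from the end where $|r|$ is largest, and put
$a_B:=\max_B|r_l|$.

The first block of an interval is a single point. Any other block $B$ has a
predecessor $B'$ with $|B|\le2|B'|$ and $a_B\le\min_{B'}|r_l|$. It follows that
$\sum_B|B|a_B^2\le3\|r\|^2\le3$. Moreover,
$$r=\int_0^1\sum_B\pm a_B{\bf 1}_{\{l\in B:\ |r_l|>\vartheta a_B\}}\,
d\vartheta ,$$
with the sign that $r$ has on $B$. The level sets are intervals, so the
integrand lies in $\cG$, with $c_B=\pm a_B\sqrt{|B|}$. Hence
$r\in{\rm conv}(\cG)$. Apply this to the real and imaginary parts of $\FF u$.

b) Fix an admissible partition and $0<\delta\le1$. In a block $B$, round the
end points of intervals to a grid of spacing
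$\max\{1,\lfloor\delta^2|B|/2\rfloor\}$. This changes at most $\delta^2|B|$
entries of an indicator. So the vectors ${\bf 1}_I/\sqrt{|B|}$, $I\subset B$,
have a $\delta$-net of size $(C/\delta)^4$, whatever the length of $B$. The
ball of coefficients $(c_B)$ has a $\delta$-net of size $(C/\delta)^{CD_k}$.
As the blocks are disjoint, these nets combine to a $3\delta$-net for the part
of $\cG$ belonging to the partition. Taking the union over all admissible
partitions gives the bound.

c) A difference $g-g'$ is piecewise constant on at most $CD_k$ disjoint
intervals. Their normalized indicators are orthonormal. The Cauchy--Schwarz
inequality thus gives $\|\beta\|_1\le\sqrt{CD_k}\,\|g-g'\|$.
\hfill$\square$

\begin{thebibliography}{99}\small

\bibitem{BYE} R. Bar-Yehuda and S. Even. A linear-time approximation algorithm
for the weighted vertex cover problem. \emph{J. Algorithms} 2, 1981.

\bibitem{Beling} P. A. Beling. Exact algorithms for linear programming over
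algebraic extensions. \emph{Algorithmica} 31, 2001.

\bibitem{Bellec} P. C. Bellec. Sharp oracle inequalities for least squares
estimators in shape restricted regression. \emph{Ann. Statist.} 46, 2018.

\bibitem{BTR} B. N. Bhaskar, G. Tang and B. Recht. Atomic norm denoising with
applications to line spectral estimation. \emph{IEEE Trans. Signal Process.}
61, 2013.

\bibitem{BM} L. Birg\'e and P. Massart. Gaussian model selection.
\emph{J. Eur. Math. Soc.} 3, 2001.

\bibitem{BDJR} S. Brugiapaglia, S. Dirksen, H. C. Jung and H. Rauhut. Sparse
recovery in bounded Riesz systems with applications to numerical methods for
PDEs. \emph{Appl. Comput. Harmon. Anal.} 53, 2021.

\bibitem{BIK} W. Burstein, A. Iosevich and B. Krause. Fourier ratio and
restricted isometry via entropic descent. arXiv:2609.22568, 2026.

\bibitem{CKPS} X. Chen, D. M. Kane, E. Price and Z. Song. Fourier-sparse
interpolation without a frequency gap. \emph{FOCS}, 2016.

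\bibitem{CP} X. Chen and E. Price. Active regression via linear-sample
sparsification. \emph{COLT}, 2019.

\bibitem{CC} Y. Chen and Y. Chi. Robust spectral compressed sensing via
structured matrix completion. \emph{IEEE Trans. Inform. Theory} 60, 2014.

\bibitem{Cheney} E. W. Cheney. \emph{Introduction to Approximation Theory}.
McGraw-Hill, 1966.

\bibitem{Clarkson} K. L. Clarkson. Las Vegas algorithms for linear and integer
programming when the dimension is small. \emph{J. ACM} 42, 1995.

\bibitem{DPP} N. Derevianko, G. Plonka and M. Petz. From ESPRIT to ESPIRA:
estimation of signal parameters by iterative rational approximation.
\emph{IMA J. Numer. Anal.} 43, 2023.

\bibitem{ELMM} Y. C. Eldar, J. Li, C. Musco and C. Musco. Sample efficient
Toeplitz covariance estimation. \emph{SODA}, 2020.

\bibitem{HJNO} Z. Harchaoui, A. Juditsky, A. Nemirovski and D. Ostrovsky.
Adaptive recovery of signals by convex optimization. \emph{COLT}, 2015.

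\bibitem{HIS} C. Hegde, P. Indyk and L. Schmidt. Approximation algorithms for
model-based compressive sensing. \emph{IEEE Trans. Inform. Theory} 61, 2015.

\bibitem{JN} A. Juditsky and A. Nemirovski. Nonparametric denoising of signals
with unknown local structure, I: oracle inequalities.
\emph{Appl. Comput. Harmon. Anal.} 27, 2009.

\bibitem{KW} F. Krahmer and R. Ward. Stable and robust sampling strategies for
compressive imaging. \emph{IEEE Trans. Image Process.} 23, 2014.

\bibitem{Mar} I. Markovsky. Structured low-rank approximation and its
applications. \emph{Automatica} 44, 2008.

\bibitem{Ost} D. M. Ostrovskii. Near-optimal and tractable estimation under
shift-invariance. arXiv:2411.03383, 2024.

\bibitem{RV} M. Rudelson and R. Vershynin. On sparse reconstruction from
Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.} 61, 2008.

\bibitem{SSWZ} Z. Song, B. Sun, O. Weinstein and R. Zhang. Quartic samples
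suffice for Fourier interpolation. \emph{FOCS}, 2023.

\bibitem{SMD} K. C. Sou, A. Megretski and L. Daniel. A quasi-convex
optimization approach to parameterized model order reduction.
\emph{IEEE Trans. Comput.-Aided Design} 27, 2008.

\bibitem{TBR} G. Tang, B. N. Bhaskar and B. Recht. Near minimax line spectral
estimation. \emph{IEEE Trans. Inform. Theory} 61, 2015.

\bibitem{TBSR} G. Tang, B. N. Bhaskar, P. Shah and B. Recht. Compressed
sensing off the grid. \emph{IEEE Trans. Inform. Theory} 59, 2013.

\bibitem{vdGL} S. van de Geer and J. Lederer. The Lasso, correlated design,
and improved oracle inequalities. \emph{IMS Collections} 9, 2013.
arXiv:1107.0189.

\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge
University Press, 2018.

\bibitem{WB} L. R. Welch and E. R. Berlekamp. Error correction for algebraic
block codes. US Patent 4,633,470, 1986.

\bibitem{ZWJ} Y. Zhang, M. J. Wainwright and M. I. Jordan. Lower bounds on the
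performance of polynomial-time algorithms for sparse linear regression.
\emph{COLT}, 2014.

\end{thebibliography}
\end{document}
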